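# Traces of Sobolev homeomorphisms in three dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the boundary values of $W^{1,p}$-homeomorphisms between Lipschitz domains in $\mathbb R^3$ for $p>2$ and for $p=1$. For $2<p<\infty$, a boundary homeomorphism that extends topologically has a homeomorphic extension in $W^{1,p}$ if and only if it lies in the trace space $W^{1-1/p,p}$. For $p=1$, such an extension always exists. The range of exponents is sharp: some homeomorphism of the sphere has a continuous extension in $W^{1,2}$, but no homeomorphic extension in $W^{1,p}$ for any $p>1$. In these ranges this solves the characterization problem studied by Hencl, Koski and Onninen. The motivation comes from non-linear elasticity, where deformations have to be injective.

## 1. Introduction

In hyperelasticity, a body $X\subset\mathbb R^3$ with prescribed boundary placement $\varphi:\partial X\to\partial Y$ is brought to equilibrium by minimizing a stored energy $\int_X W(Dh)\,dx$. Since matter must not interpenetrate, the natural class of competitors is

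$$
\mathcal H^p_\varphi(X,Y)=\big\{h\in W^{1,p}(X;\mathbb R^3):\ h:\overline X\to\overline Y\text{ is a homeomorphism},\ h|_{\partial X}=\varphi\big\}.
$$

Before discussing lower semicontinuity or relaxation on this class, one has to know *for which $\varphi$ it is non-empty*. Existence and invertibility theorems, beginning with [4], take a suitable injective competitor as a hypothesis.

The same question arises whenever injective maps are to be glued. Benešová and Kampschulte [6] characterized the gradient Young measures generated by planar quasiconformal maps by means of the Beurling–Ahlfors extension [7]. They identified the missing trace theory as the obstacle to treating larger classes of homeomorphisms. Here we study that theory for Sobolev homeomorphisms in the physical dimension.

In the plane, much is known. If the target is convex, the $p$-harmonic extension of a boundary homeomorphism is injective [2], and so the usual trace condition suffices. We refer to [15] for Lipschitz targets, to [14] for recent work on rough targets, and to [3] for maps of integrable distortion.

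In space, harmonic extension can destroy injectivity [16]. Quasiconformal boundary maps do extend [1, 20], but the proofs rely on the compactness of that class. The closest earlier work is by Hencl, Koski and Onninen [11]. They obtain an extension in $W^{1,p}$ under a summability condition on the *lengths* of the images of a dyadic grid. In particular, boundary homeomorphisms in $W^{1,r}$ extend to $W^{1,p}$ for $p<3r/2$. A map in the trace space, however, need not have rectifiable images of grid curves. The recent solution of the three-dimensional Ball–Evans problem [19] approximates a given Sobolev homeomorphism, and so does not address the existence of one.

We show that for $p>2$ injectivity imposes no analytic restriction on the boundary values. For $1<p\le2$ it does, because a boundary map can link distant parts of the body through a set of very small capacity.

As in [11, 20], the extension is assembled from approximations of $\varphi$ at all scales and from isotopies between them. The main difficulty is to bound their gradients by the *oscillation* of $\varphi$ alone. We therefore slice by the height in the target, and regularize each slice by boundedly many $q$-harmonic replacements. The use of such replacements, followed by smoothing, is due to Iwaniec, Kovalev and Onninen [13]. Here they serve to create gradient bounds for a map that has none. Their locality, combined with the Edwards–Kirby theorem [8] and Alexander's trick, then yields the isotopies. The counterexample uses linking numbers, which were applied to Sobolev homeomorphisms in [12].

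The results are stated in Section 2, and the tools we quote are collected in Section 3. Section 4 contains the proofs of the theorems. The construction of the slices and isotopies is carried out in Section 5.

### 1.1. Background on traces

Throughout, $X,Y\subset\mathbb R^3$ are bounded Lipschitz domains. By Gagliardo's theorem [9], the trace space of $W^{1,1}(X)$ is $L^1(\partial X)$. For $1<p<\infty$, the trace space of $W^{1,p}(X)$ is $W^{1-1/p,p}(\partial X)$, defined by

$$
\int_{\partial X}\int_{\partial X}\frac{|\varphi(x)-\varphi(x')|^p}{|x-x'|^{p+1}}\,dx\,dx'<\infty. \tag{1.1}
$$

If $\varphi$ is also continuous, its standard extension by averaging is continuous up to the boundary. We shall also use the condition

$$
\int_0^1\!\int_{\partial X}\Big(\frac{\omega_\varphi(x,t)}{t}\Big)^p dx\,dt<\infty,\qquad \omega_\varphi(x,t):=\operatorname{diam}\varphi\big(\partial X\cap B(x,t)\big). \tag{1.2}
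$$

We call a homeomorphism $\varphi:\partial X\to\partial Y$ *extendable* if it is the restriction of a homeomorphism $\overline X\to\overline Y$. For balls this is automatic.

A Lipschitz domain is bi-Lipschitz equivalent to a smooth one; one moves its boundary along a smooth transversal vector field (cf. [5]). All our statements are bi-Lipschitz invariant. So in the proofs we assume that $M=\partial X$ and $N=\partial Y$ are smooth closed surfaces.

### 1.2. Basic notation

From now on $B(x,r)\subset M$ and $D(z,r)\subset N$ are open geodesic discs, and distances on $M$ and $N$ are geodesic. We write $d(F,G)$ for the uniform distance of two maps. We fix $r_0\in(0,1)$ such that normal coordinates on $M$ and $N$ are $2$-bi-Lipschitz on discs of radius $20r_0$, and put $s_k=2^{-k}$. An isotopy $\Phi:M\times[0,1]\to N$ is called bi-Lipschitz if $(x,\theta)\mapsto(\Phi(x,\theta),\theta)$ is bi-Lipschitz.

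A *gauge* is a $\frac12$-Lipschitz function $\tau:M\to(0,r_0]$. For a fixed exponent $q>2$, a function $g\ge0$ on $M$, and a map $F:M\to N$, we set

$$
E(g;x,r)=r^{q-2}\int_{B(x,r)}g^q,\qquad [g]_\tau=\sup_x E\big(g;x,\tau(x)\big)^{1/q},\qquad \operatorname{osc}_\tau F=\sup_x\operatorname{diam}F\big(B(x,\tau(x))\big).
$$

We abbreviate $[F]_\tau=[\,|DF|\,]_\tau$, and likewise for $E$. For gauges $\tau'\le\tau$, for $0<\kappa\le1$ and for $1\le p\le q$,

$$
[g]_{\tau'}\le[g]_\tau,\qquad [g]_\tau\le C_\kappa[g]_{\kappa\tau},\qquad \int_M\tau g^p\le C[g]_\tau^p\int_M\tau^{1-p}. \tag{1.3}
$$

The first inequality holds because $q>2$. Since $\tau$ is comparable to $\tau(x)$ on $B(x,\tau(x))$, the second follows by covering, and the third by Fubini's theorem and Hölder's inequality.

## 2. Main results

We start with the characterization of traces.

**Theorem 2.1.** *Let $2<p<\infty$, and let $\varphi:\partial X\to\partial Y$ be an extendable homeomorphism. The following are equivalent:*

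1. *$\varphi\in W^{1-1/p,p}(\partial X;\mathbb R^3)$;*
2. *$\varphi$ satisfies (1.2);*
3. *$\mathcal H^p_\varphi(X,Y)\neq\emptyset$.*

*In this case the extension can be chosen locally bi-Lipschitz in $X$.*

The constructive part of this theorem holds for every exponent.

**Theorem 2.2.** *Let $\varphi:\partial X\to\partial Y$ be an extendable homeomorphism. If $p=1$, or if $1<p<\infty$ and (1.2) holds, then $\mathcal H^p_\varphi(X,Y)$ contains a map that is locally bi-Lipschitz in $X$.*

For the remaining exponents the trace condition is not enough.

**Theorem 2.3.** *For every $X$ there is an extendable homeomorphism $\varphi:\partial X\to\partial X$ that has a continuous extension in $W^{1,2}(X;\mathbb R^3)$, while $\mathcal H^p_\varphi(X,X)=\emptyset$ for every $p>1$.*

Thus, for $1\le p<\infty$, Gagliardo's extension theorem remains true within the class of homeomorphisms *if and only if $p=1$ or $p>2$*.

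**Remark 2.4 (Integrable distortion).** Let $f:Y\to X$ be locally bi-Lipschitz and bijective, with inner distortion $K_f=|\operatorname{adj}Df|^3/(\det Df)^2$, where $|\cdot|$ is the operator norm. A change of variables gives $\int_YK_f=\int_X|Df^{-1}|^3$. By Theorem 2.1, an extendable $\psi:\partial Y\to\partial X$ therefore has a homeomorphic extension of this kind with $K_f\in L^1(Y)$ if and only if $\psi^{-1}\in W^{2/3,3}(\partial X;\mathbb R^3)$. This is the spatial counterpart of the extension theorem in [3].

**Remark 2.5 (Sufficient conditions).** Condition (1.2) holds for every $\varphi\in C^{0,\alpha}$ with $\alpha>1-1/p$.

It also holds for homeomorphisms $\varphi\in W^{1,r}$ with $r>1$ at the endpoint $p=3r/2$. Indeed, for small $t$, the diameter of $\varphi(B(x,t))$ is controlled by the length of the image of any concentric circle with radius in $(t,2t)$. Hence $\omega_\varphi(x,t)/t\le C\min\{\mathcal M|D\varphi|(x),\,t^{-2/r}\}$, where $\mathcal M$ is the maximal operator. The integral in $t$ of the $p$-th power of this bound is at most $C(1+(\mathcal M|D\varphi|)^r)$, which is integrable.

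**Remark 2.6 (What is not proved).** We do not identify the exact trace class for $1<p\le2$. Our extensions also come with no quantitative lower bound on the Jacobian. Hence they do not describe the traces of deformations whose energy blows up at a prescribed rate under compression.

## 3. Some auxiliary results on homeomorphisms of surfaces

**Lemma 3.1 (Injectivity of $q$-harmonic extensions; [2, Theorem 5.1], see also [13]).** *Let $U\subset\mathbb R^2$ be a smooth Jordan domain and $D$ a disc. Let $f\in W^{1,q}(U;\mathbb R^2)\cap C(\overline U;\mathbb R^2)$ map $\partial U$ homeomorphically onto $\partial D$. If both coordinates of $f$ solve $\operatorname{div}(|\nabla u|^{q-2}\nabla u)=0$, then $f$ is a homeomorphism of $\overline U$ onto $\overline D$.*

**Lemma 3.2 (Sobolev smoothing; [13, Theorem 1.1]).** *Let $f:\Omega\to\Omega'$ be a $W^{1,q}$-homeomorphism of bounded planar domains that is a smooth diffeomorphism outside a compact subset of $\Omega$. Then $f$ is the limit, uniformly and in $W^{1,q}$, of smooth diffeomorphisms $\Omega\to\Omega'$ that agree with $f$ outside compact subsets of $\Omega$.*

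**Lemma 3.3 (Topological smoothing; [17, 18], and [10] for surfaces).** *Let $f$ be a homeomorphism between compact smooth manifolds of dimension two or three. Suppose that $f$ is a diffeomorphism near a closed set $K$ containing the boundary. Then $f$ is a uniform limit of diffeomorphisms that agree with $f$ near $K$.*

**Lemma 3.4 (Fragmentation).** *Let $O_1,\dots,O_m$ be an open cover of $N$, and let $\varepsilon>0$. There is $\delta>0$ with the following property. Every diffeomorphism $g$ of $N$ with $d(g,\mathrm{id})<\delta$ is a composition $g_1\circ\dots\circ g_m$ of diffeomorphisms such that $\operatorname{supp}g_j\subset O_j$ and $d(g_j,\mathrm{id})<\varepsilon$.*

*Proof.* Choose compact sets $K_j\subset O_j$ that cover $N$. Suppose that $g$ is the identity on a fixed neighbourhood of $K_1\cup\dots\cup K_{j-1}$.

If $g$ is close enough to the identity, the Edwards–Kirby theorem [8, Theorem 5.1] gives a homeomorphism $g_j$, as close to the identity as we wish, with these properties. It equals $g$ on a fixed neighbourhood of $K_j$. It is the identity outside a compact subset of $O_j$, and on a fixed smaller neighbourhood of $K_1\cup\dots\cup K_{j-1}$.

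By Lemma 3.3, after shrinking the neighbourhoods, we may take $g_j$ to be a diffeomorphism. Now replace $g$ by $g_j^{-1}\circ g$ and continue. After $m$ steps we reach the identity. ∎

The next lemma should be compared with the dyadic description of the trace space in [11].

**Lemma 3.5 (Oscillation).** *If $p>2$, then every homeomorphism $\varphi:M\to N$ satisfying (1.1) satisfies (1.2).*

*Proof.* Let $H\in W^{1,p}$ be a continuous extension of $\varphi$ to $M\times[0,r_0]$, and fix $p_0\in(2,p)$. Only small $t$ matter. For $r\in(t,2t)$, the set $\varphi(B(x,r))$ is then a Jordan domain in a normal chart of $N$. Therefore $\omega_\varphi(x,t)\le C\operatorname{diam}\varphi(\partial B(x,r))$.

The circle $\partial B(x,r)$ bounds a hemisphere $S_r$ in $M\times[0,r_0]$. For a.e. $r$, Morrey's inequality on $S_r$ gives

$$
\omega_\varphi(x,t)^{p_0}\le Cr^{p_0-2}\int_{S_r}|DH|^{p_0}.
$$

Averaging over $r$, we obtain $(\omega_\varphi(x,t)/t)^{p_0}\le C\,\mathcal M(|DH|^{p_0})(x,t)$, with the maximal operator of the three-dimensional collar. This operator is bounded on $L^{p/p_0}$, and (1.2) follows. ∎

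## 4. Proofs of the main theorems

*Proof of Theorem 2.2.* Put $q=p+2$, and let $\eta$ be the constant from Proposition 5.1 below.

*Step 1: the gauges.* Define

$$
\rho_k(x)=\sup\{t\in(0,r_0]:\operatorname{diam}\varphi(B(x,t))\le\eta s_k\},\qquad \tau_k=\tfrac12\min_{0\le j\le k}2^{j-k}\rho_j .
$$

Each $\rho_k$ is positive and $1$-Lipschitz. Hence $\tau_k$ is a gauge, $\tau_{k+1}\le\tau_k/2$, and $\operatorname{osc}_{\tau_k}\varphi\le\eta s_k$. We claim that

$$
\sum_k s_k^p\int_M\tau_k^{1-p}<\infty. \tag{4.1}
$$

For $p=1$ this is obvious. For $p>1$ we have

$$
\sum_k s_k^p\tau_k^{1-p}\le2^{p-1}\sum_j s_j^p\rho_j^{1-p}\sum_{k\ge j}2^{j-k}=2^p\sum_js_j^p\Big(r_0^{1-p}+(p-1)\int_{\rho_j}^{r_0}\frac{dt}{t^p}\Big).
$$

If $\rho_j(x)<t\le r_0$, then $\eta s_j<\operatorname{diam}\varphi(B(x,t))$. So the sum of $s_j^p$ over these $j$ is at most $C\omega_\varphi(x,t)^p$, and (4.1) follows from (1.2).

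*Step 2: the extension in a collar.* Identify collars of the boundaries with $M\times[0,t_1]$ and $N\times[0,t_1]$. Let $F_k,\Phi_k,g_k$ for $k\ge k_0$ be given by Proposition 5.1. We take $k_0$ so large that $\tau_{k_0},s_{k_0}<t_1/2$.

We define homeomorphisms $\Psi_v:M\to N$ for $0\le v\le s_{k_0}$ as follows:

- on $[s_{k+1},\frac32s_{k+1}]$ we run through the isotopy $\Phi_k$ at constant speed;
- on $[\frac32s_{k+1},s_k]$ we put $\Psi_v=F_k$;
- $\Psi_0=\varphi$.

By Proposition 5.1(3), this family is continuous up to $v=0$, and $|\partial_v\Psi|\le C$.

Let $v(x,\cdot)$ be the function that is affine between the successive nodes

$$
v(x,\tau_k(x))=s_k,\qquad v\big(x,\tfrac32\tau_{k+1}(x)\big)=\tfrac32s_{k+1}\qquad(k\ge k_0),
$$

with $v(x,0)=0$. Set

$$
h(x,t)=\big(\Psi_{v(x,t)}(x),\,v(x,t)\big),\qquad 0\le t\le\tau_{k_0}(x).
$$

This is the composition of the homeomorphisms $(x,t)\mapsto(x,v(x,t))$ and $(x,v)\mapsto(\Psi_v(x),v)$. Both are locally bi-Lipschitz away from the boundary, and $h(\cdot,0)=(\varphi,0)$.

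In the layer $\tau_{k+1}<t<\frac32\tau_{k+1}$ we have $|\nabla v|\le Cs_k/\tau_{k+1}$, and hence

$$
|Dh|\le C\big(g_k+s_k/\tau_{k+1}\big).
$$

The layer $\frac32\tau_{k+1}<t<\tau_k$ has thickness between $\tau_k/4$ and $\tau_k$. So in that layer

$$
|Dh|\le C\big(|DF_k|+s_k/\tau_k\big).
$$

By (1.3) and Proposition 5.1, the two layers together contribute at most $Cs_k^p\int_M(\tau_{k+1}^{1-p}+\tau_k^{1-p})$ to $\int|Dh|^p$. The sum over $k$ is finite by (4.1).

*Step 3: the interior.* Continue $h$ to the rest of the collar by $(F_{k_0}(x),v)$, with $v$ affine in $t$ and $v=t_1$ at $t=t_1$. Let $X_1,Y_1$ be the closures of the complements of the collars. They are diffeomorphic to $\overline X$ and $\overline Y$.

The map $F_{k_0}$ is isotopic to the extendable map $\varphi$. Hence there is a homeomorphism $X_1\to Y_1$ that equals $F_{k_0}\times\mathrm{id}$ near the boundary. By Lemma 3.3 it can be chosen to be a diffeomorphism. This completes $h$ to a locally bi-Lipschitz element of $\mathcal H^p_\varphi(X,Y)$. ∎

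*Proof of Theorem 2.1.* Lemma 3.5 shows that (1) implies (2), and Theorem 2.2 shows that (2) implies (3). The trace theorem shows that (3) implies (1). ∎

For Theorem 2.3 we need a building block. Let $B_r$ be the planar disc of radius $r$ about the origin, and $B_r^+$ the closed upper half-ball over it. We write $H^{1/2}=W^{1/2,2}$.

**Lemma 4.1 (Linking at bounded cost).** *There are constants $C,c>0$ and homeomorphisms $\varphi_n$ of $\mathbb R^2$, $n\ge2$, equal to the identity outside $B_3$, such that $\|\varphi_n-\mathrm{id}\|_{H^{1/2}}\le C$ and the following holds. Let $h:B_4^+\to\mathbb R^3$ be a continuous injection of class $W^{1,1}$, with $h(x,0)=(\varphi_n(x),0)$ and $h_3(x,t)>0$ for $t>0$. Then*

$$
\int_{B_2\times(0,2/n)}|Dh|\ge c. \tag{4.2}
$$

*Proof.* The map will be a Dehn twist along a strongly oscillating curve, followed by a map that nearly collapses this curve onto a segment.

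*Step 1: definition.* We fix the following Lipschitz functions, all independent of $n$:

- $\varrho$ is non-decreasing, $\varrho(r)=r$ outside $[\frac14,2]$, and $\varrho=1$ on $[\frac12,\frac32]$;
- $\zeta$ has values in $[0,1]$, vanishes outside $[\frac14,2]$, and equals $1$ on $[\frac12,\frac32]$;
- $\chi$ has values in $[0,1]$, vanishes outside $[-1,1]$, and equals $1$ on $[-\frac12,\frac12]$;
- $\mu$ is $\pi$-periodic, $\nu$ vanishes outside $[-2,2]$, both have derivative at most $1$, and both equal the identity on $[-1,1]$;
- $f=0$ for $r\le\frac34$, $f=2\pi$ for $r\ge\frac54$, and $f$ is affine in between.

For $\lambda\in[0,1]$ put

$$
S_\lambda(re^{i\vartheta})=\big((1-\lambda)\varrho(r)+\lambda r\big)\,e^{i(\vartheta-(1-\lambda)\zeta(r)\mu(\vartheta)+f(r))},
$$

$$
V_\lambda(x)=\big(x_1,\ x_2-(1-\lambda)\chi(x_1/2)\nu(x_2)\big).
$$

Let $P=\{re^{i\vartheta}:|r-1|\le\frac12,\ |\vartheta|\le1\}$. On $\pm P$ we have $V_0S_0=\pm(\cos f(r),0)$.

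Let $\gamma(\vartheta)=\frac14\sin2\pi n\vartheta$ for $|\vartheta|\le\frac12$, and $\gamma=0$ otherwise. Let $\ell$ be an even Lipschitz function, non-increasing on $[0,\infty)$, with $\ell(0)=1$ and support in $[-\frac1{16},\frac1{16}]$. On $P$ define

$$
\xi=r-1-\gamma(\vartheta),\qquad b=1+(1-\chi(\vartheta))(r-1)+\tfrac12\chi(\vartheta)\operatorname{sgn}(\xi)\,(1-\ell(\xi)),
$$

$$
\beta_\lambda(re^{i\vartheta})=\big((1-\lambda)b+\lambda r\big)e^{i\vartheta}.
$$

The function $b$ is non-decreasing in $r$, and $b=r$ on $\partial P$. We extend $\beta_\lambda$ to $-P$ as an odd map, and by the identity elsewhere.

For $\lambda>0$, the maps $S_\lambda,V_\lambda,\beta_\lambda$ are orientation-preserving homeomorphisms, equal to the identity outside $B_3$. We shall take $\varphi_n=V_\lambda S_\lambda\beta_\lambda$, with $\ell$ and then $\lambda$ chosen depending on $n$.

*Step 2: the trace norm.* Let $L=\chi(\vartheta)\ell(\xi)$ on $P$. Extend it evenly to $-P$, and by zero elsewhere. Since $\gamma=0$ wherever $\chi\ne1$, we have on $P$

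$$
|b-1|=(1-\chi)|r-1|+\tfrac12(\chi-L).
$$

Moreover, $\cos f(b)$ is a fixed Lipschitz function of $|b-1|$. Hence $u=V_0S_0\beta_0$ satisfies

$$
|u(x)-u(x')|\le C|x-x'|+C|L(x)-L(x')|,
$$

with $C$ independent of $n$ and $\ell$.

A bi-Lipschitz change of variables gives $\|L\|_{H^{1/2}}\le C_n\|\ell\|_{H^{1/2}(\mathbb R)}$. Points have zero $H^{1/2}$-capacity on the line, so a logarithmic cut-off $\ell$ makes the right-hand side at most $1$. Then $\|u-\mathrm{id}\|_{H^{1/2}}\le C$.

For this $\ell$, the maps $V_\lambda S_\lambda\beta_\lambda$ are uniformly Lipschitz and converge uniformly to $u$ as $\lambda\to0$. By interpolation they converge in $H^{1/2}$. We choose $\lambda\in(0,\frac18)$ so small that $\|\varphi_n-u\|_{H^{1/2}}\le1$, and that $V_\lambda S_\lambda$ maps $\pm(P\cap\{|r-1|\ge\frac14\})$ into the disc of radius $\frac14$ about $(\pm1,0)$.

*Step 3: linking.* The set

$$
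A=\{re^{i\vartheta}:|r-1|\le\tfrac1{16},\ |\vartheta|\le\tfrac14,\ \sin2\pi n\vartheta\ge\tfrac12\}
$$

has area bounded below independently of $n$. For $a\in\pm A$, let $a'=ae^{i/(2n)}$, and let $\alpha_a$ be the short circular arc from $a$ to $a'$. We have $\xi\le-\frac1{16}$ at $a$ and $\xi\ge\frac1{16}$ at $a'$. Therefore

$$
|\beta_\lambda(a)|<\tfrac34,\qquad|\beta_\lambda(a')|>\tfrac54. \tag{4.3}
$$

For $t\in(\frac1n,\frac2n)$, let $\Gamma(a,t)$ be the arch formed by the top and the two vertical sides of $\alpha_a\times[0,t]$.

We claim that $\operatorname{diam}h(\Gamma(a,t))\ge\frac12$ either for all $a\in A$ and all $t$, or for all $a\in-A$ and all $t$. Suppose not. Then there are $a\in A$, $e\in-A$ and $t,\bar t$ such that

$$
h(\Gamma(a,t))\subset\{x_1>0\},\qquad h(\Gamma(e,\bar t))\subset\{x_1<0\}.
$$

Close $h(\Gamma(e,\bar t))$ to a loop $\Lambda\subset\{x_1<0\}$ by an arc below the plane $\{x_3=0\}$. This loop crosses the plane exactly at $\varphi_n(e)$ and $\varphi_n(e')$, in opposite directions.

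By injectivity, the disc $h(\alpha_a\times[0,t])$ misses $\Lambda$. So its boundary has linking number zero with $\Lambda$. Within $\{x_1>0\}$ we can deform $h(\Gamma(a,t))$ to a segment in the plane. Thus the planar loop $\mathcal C$, formed by $\varphi_n(\alpha_a)$ and this segment, also has linking number zero with $\Lambda$. This means that $\mathcal C$ has the same winding number about $\varphi_n(e)$ and $\varphi_n(e')$.

On the other hand, by (4.3), the path $\beta_\lambda(\alpha_a)$ is homotopic in $P$, with fixed endpoints, to a path that runs in $P\cap\{r\le\frac34\}$, then along the real segment $[\frac34,\frac54]$, and then in $P\cap\{r\ge\frac54\}$. The image of this homotopy under $V_\lambda S_\lambda$ avoids $\varphi_n(e)$ and $\varphi_n(e')$, because $\beta_\lambda(e),\beta_\lambda(e')\in-P$.

The first and last pieces are mapped into $\{x_1>0\}$. The map $S_\lambda$ sends the middle piece to a spiral that turns once about the origin, inside the annulus $S_\lambda(\{\frac34\le r\le\frac54\})$. Close this spiral along the positive real axis. By (4.3), the resulting loop winds once about $S_\lambda\beta_\lambda(e)$ and does not wind about $S_\lambda\beta_\lambda(e')$. The map $V_\lambda$ preserves winding numbers and fixes the real axis. So the two winding numbers of $\mathcal C$ differ by one, which is a contradiction.

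*Step 4: averaging.* For a.e. $(a,t)$, the length of $h(\Gamma(a,t))$ is at most $\int_{\Gamma(a,t)}|Dh|$. By Fubini's theorem, the mean of this integral over $(a,t)\in\pm A\times(\frac1n,\frac2n)$ is at most $C\int_{B_2\times(0,2/n)}|Dh|$. Together with Step 3 this gives (4.2). ∎

*Proof of Theorem 2.3.* Flatten $\partial X$ near a boundary point. In this chart choose disjoint discs with centres $x_j\to0$ and radii $4r_j$, where $r_j=c\,2^{-j}$, and put $n_j=2^{j^2}$. Define

$$
\varphi(x)=x_j+r_j\,\varphi_{n_j}\big((x-x_j)/r_j\big)
$$

in the $j$-th disc, and $\varphi=\mathrm{id}$ elsewhere. This is a homeomorphism supported in a disc. By Alexander's trick it is isotopic to the identity, and hence extendable.

Each $\varphi_n-\mathrm{id}$ has a continuous extension, supported in $B_4^+$, whose supremum and Dirichlet energy are bounded independently of $n$. After rescaling, these extensions have disjoint supports, size $O(r_j)$ and energy $O(r_j^3)$. Their sum, added to the identity, is a continuous $W^{1,2}$-extension of $\varphi$.

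Suppose that $h\in\mathcal H^p_\varphi(X,X)$ for some $p>1$. For large $j$ we may apply (4.2) to a rescaling of $h$ about $x_j$. With Hölder's inequality this gives

$$
c\,r_j^3\le C\|Dh\|_{L^p}\big(r_j^3/n_j\big)^{1-1/p},
$$

which fails as $j\to\infty$. ∎

## 5. Regularization and isotopy with gradient bounds

It remains to construct the slices and isotopies used in the proof of Theorem 2.2.

**Proposition 5.1.** *There are $\eta,C>0$, depending only on $M,N,q$, with the following property. Let $\varphi:M\to N$ be a homeomorphism, and let $\tau_0\ge\tau_1\ge\dots$ be gauges with $\operatorname{osc}_{\tau_k}\varphi\le\eta s_k$. Then for all large $k$ there are diffeomorphisms $F_k:M\to N$, bi-Lipschitz isotopies $\Phi_k$ from $F_{k+1}$ to $F_k$, and functions $g_k$ on $M$, such that*

1. *$[F_k]_{\tau_k}\le Cs_k$;*
2. *$|D_x\Phi_k(x,\theta)|\le g_k(x)$ and $[g_k]_{\tau_{k+1}}\le Cs_k$;*
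3. *$|\partial_\theta\Phi_k|\le Cs_k$ and $d(\Phi_k(\cdot,\theta),\varphi)\le Cs_k$.*

We shall build an operator that turns any diffeomorphism of small oscillation into one with bounded gradient, and that acts locally in the target. Applied to smooth approximations of $\varphi$, it gives the maps $F_k$. Applied once more, to a chain of local modifications leading from $F_{k+1}$ to $F_k$, it gives the isotopy.

**Construction 5.2 (Covering of the target).** For small $\sigma>0$, fix a maximal $\sigma$-separated set $Z_\sigma\subset N$. It has at most $C\sigma^{-2}$ points, and the discs $D(z,\sigma)$, $z\in Z_\sigma$, cover $N$. Split $Z_\sigma$ into $100\sigma$-separated classes $Z_\sigma^1,\dots,Z_\sigma^m$. The number $m$ can be taken to depend only on $N$.

**Construction 5.3 (Sweeps).** Let $F:M\to N$ be a diffeomorphism, and fix a class $Z^j_\sigma$. For each $z\in Z_\sigma^j$ use normal coordinates about $F^{-1}(z)$ and about $z$, and proceed as follows.

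1. In $U_z=F^{-1}(D(z,3\sigma))$, replace each coordinate of $F$ by the $q$-harmonic function with the same boundary values. By Lemma 3.1 this yields a $W^{1,q}$-homeomorphism.
2. Using Lemma 3.2 in $F^{-1}(D(z,4\sigma))$, replace the result by a diffeomorphism. We require an error of at most $\sigma^2$, both uniformly and for the gradient in $L^q$.

The choices involved are made once and for all, as functions of $z$, $\sigma$ and the restriction of $F^{-1}$ to $D(z,4\sigma)$.

The resulting diffeomorphism $F'$ is the *sweep* of $F$ over $Z^j_\sigma$. It satisfies $d(F,F')\le8\sigma$. We write $F^0=F$, let $F^j$ be the sweep of $F^{j-1}$ over $Z_\sigma^j$, and put $R_\sigma F=F^m$.

The construction requires $F^{-1}(D(z,4\sigma))\subset B(F^{-1}(z),r_0)$, and we assume this throughout. In the proof of Proposition 5.1 we have $\sigma\le s_k$, and all maps lie within $Cs_k$ of $\varphi$. So the requirement holds for large $k$, by the uniform continuity of $\varphi^{-1}$.

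The following estimates for a single sweep are proved at the end of the section.

**Lemma 5.4.** *Let $F'$ be a sweep of $F$, let $U$ be the union of the corresponding sets $U_z$, and let $r\le r_0$. There are constants $C$ and $C_1\ge2$, depending only on $M,N,q$, such that:*

1. *$E(F';x,r/2)\le C\big(E(F;x,r)+\sigma^q\big)$ for every $x$;*
2. *$E(F';x,r/2)\le C\sigma^q$ if $B(x,r)\subset U$;*
3. *for each $\varepsilon\in(0,1]$ there is $\kappa\in(0,1]$, depending only on $\varepsilon,M,N,q$, such that $\sigma\le\varepsilon$ and $\operatorname{osc}_\tau F\le\varepsilon\sigma$ imply $\operatorname{osc}_{\kappa\tau}F'\le C_1\varepsilon\sigma$, for any gauge $\tau$.*

By (1) and (1.3), a sweep preserves gradient bounds:

$$
[F']_\tau\le C\big([F]_\tau+\sigma\big). \tag{5.1}
$$

The next lemma shows that all $m$ sweeps together create such a bound, however large $DF$ is. Put $\varepsilon_0=C_1^{-m}/(2m)$.

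**Lemma 5.5.** *For $\varepsilon\in(0,\varepsilon_0]$ there are $\kappa,C,\sigma_0>0$, depending only on $\varepsilon,M,N,q$, with the following property. If $\sigma\le\sigma_0$ and $\operatorname{osc}_\tau F\le\varepsilon\sigma$, then*

$$
\operatorname{osc}_{\kappa\tau}F^j\le C_1^m\varepsilon\sigma\quad(0\le j\le m),\qquad[R_\sigma F]_\tau\le C\sigma .
$$

*Proof.* The first assertion follows by applying Lemma 5.4(3) $m$ times. In particular, $\operatorname{osc}_{\kappa\tau}F^j\le\sigma/(2m)$.

For the second assertion, let

$$
O_j=\bigcup_{i\le j}\ \bigcup_{z\in Z^i_\sigma}D\big(z,(2-j/m)\sigma\big),
$$

so that $O_0=\emptyset$ and $O_m=N$. We show by induction that there are constants $c_j>0$ and $C_j$ such that

$$
F^j(x)\in O_j\quad\Longrightarrow\quad E\big(F^j;x,c_j\tau(x)\big)\le C_j\sigma^q. \tag{5.2}
$$

For $j=0$ there is nothing to prove, and we take $c_0=1$. Let $F^j(x)\in O_j$, put $r=\min\{\kappa,c_{j-1}/4\}\,\tau(x)$, and let $U$ be the set belonging to the $j$-th sweep. If $B(x,r)\subset U$, then Lemma 5.4(2) applies.

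Otherwise there is a point $x'\in B(x,r)\setminus U$. At $x'$ the sweep changes the map only by the smoothing error, which is at most $C\sigma^2$. So for small $\sigma$,

$$
\operatorname{dist}\big(F^{j-1}(x'),F^j(x)\big)\le C\sigma^2+\frac\sigma{2m}<\frac\sigma m .
$$

The point $F^{j-1}(x')$ lies in none of the discs $D(z,3\sigma)$ with $z\in Z^j_\sigma$. Hence the disc of $O_j$ that contains $F^j(x)$ belongs to a class $i<j$. Consequently $F^{j-1}(x')\in O_{j-1}$.

Since $B(x,r)\subset B(x',c_{j-1}\tau(x'))$, the induction hypothesis gives $E(F^{j-1};x,r)\le C_{j-1}\sigma^q$. Now Lemma 5.4(1) applies.

In both cases (5.2) holds with $c_j=\frac12\min\{\kappa,c_{j-1}/4\}$. For $j=m$ it says that $[R_\sigma F]_{c_m\tau}\le C\sigma$, and (1.3) finishes the proof. ∎

We turn to isotopies. We say that two diffeomorphisms $G,G':M\to N$ *differ by a $\sigma$-move* if their inverses agree outside $\bigcup_{z\in Z}D(z,5\sigma)$, for some $100\sigma$-separated set $Z$. The point of the next lemma is that no bound on $G'\circ G^{-1}$ is needed.

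**Lemma 5.6.** *Let $\sigma\le r_0$. If $G$ and $G'$ differ by a $\sigma$-move, then they are joined by a bi-Lipschitz isotopy $\Phi$ with*

$$
|D_x\Phi|\le C\big(|DG|+|DG'|\big),\qquad|\partial_\theta\Phi|\le C\sigma .
$$

*Proof.* We work in normal coordinates $w$ about each $z\in Z$. For $\lambda\in(0,1]$, let $K_\lambda$ be the radial homeomorphism that equals $\lambda w$ for $|w|\le5\sigma$, equals the identity for $|w|\ge10\sigma$, and is affine in the radius in between. Then $|DK_\lambda|\le2$ and $|\partial_\lambda K_\lambda|\le5\sigma$.

The diffeomorphism $g=G'\circ G^{-1}$ is the identity outside the discs $\{|w|<5\sigma\}$. In each chart, extend it by the identity to the plane, and let $g_\theta(w)=\theta g(w/\theta)$ with $g_0=\mathrm{id}$. This Alexander isotopy is bi-Lipschitz and is supported in the same discs. We concatenate the three paths

$$
K_\lambda\circ G\quad(\lambda:1\to\lambda_0),\qquad K_{\lambda_0}\circ g_\theta\circ G\quad(\theta:0\to1),\qquad K_\lambda\circ G'\quad(\lambda:\lambda_0\to1).
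$$

The first and third satisfy the required bounds for any $\lambda_0$. The second is constant outside the preimages of the discs, and equals $\lambda_0\,g_\theta\circ G$ inside them. So it satisfies the bounds as well, once $\lambda_0$ is small enough in terms of the Lipschitz constant of $(w,\theta)\mapsto g_\theta(w)$. ∎

*Proof of Proposition 5.1.* Put $\eta=\varepsilon_0C_1^{-m}/(32m)$, and let $k$ be large.

*Step 1: the slices.* By Lemma 3.3 we can choose diffeomorphisms $\psi_k$ with $d(\psi_k,\varphi)\le\eta s_k/2$, and with this distance as small as we like. Then $\operatorname{osc}_{\tau_k}\psi_k\le2\eta s_k$. Define

$$
F_k=R_{s_k}\psi_k .
$$

Lemma 5.5 with $\varepsilon=2\eta$ gives (1). Let $\kappa$ be the constant from that application.

*Step 2: a chain without gradient bounds.* We choose the $\psi_k$ so close to $\varphi$ that Lemma 3.4 applies to $\psi_k\circ\psi_{k+1}^{-1}$, with the cover by the sets $\bigcup_{z\in Z^j_{s_k}}D(z,2s_k)$ and with $\varepsilon=\eta s_k/(2m)$. This leads from $\psi_{k+1}$ to $\psi_k$ in $m$ steps, through maps $G$ with $\operatorname{osc}_{\tau_k}G\le3\eta s_k$.

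Before these steps we put the sweeps that define $F_{k+1}$, in reverse order. After them we put the sweeps that define $F_k$. We obtain a chain of diffeomorphisms

$$
F_{k+1}=G_0,\ G_1,\ \dots,\ G_{3m}=F_k .
$$

The inverses of two consecutive maps agree outside discs $D(z,4\sigma)$ with $100\sigma$-separated centres, where $\sigma\in\{s_k,s_{k+1}\}$. Put $\sigma'=s_k/(16m)$. By Lemma 5.5 and the choice of $\eta$,

$$
\operatorname{osc}_{\kappa\tau_{k+1}}G_i\le2C_1^m\eta s_k=\varepsilon_0\sigma'\qquad\text{for all }i .
$$

*Step 3: regularizing the chain.* Apply $R_{\sigma'}$ to every $G_i$. By Lemma 5.5 with $\varepsilon=\varepsilon_0$, and by (1.3),

$$
[R_{\sigma'}G_i]_{\tau_{k+1}}\le Cs_k .
$$

Suppose that the inverses of two maps agree on $D(z,4\sigma')$. By Construction 5.3, the inverses of their sweeps then agree there too. So one sweep enlarges the set where two inverses differ by a distance of at most $8\sigma'$. All $m$ sweeps enlarge it by at most $8m\sigma'=s_{k+1}\le\sigma$. Therefore $R_{\sigma'}G_{i-1}$ and $R_{\sigma'}G_i$ differ by a $\sigma$-move.

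The end maps $F_{k+1}$ and $F_k$ already satisfy $[\,\cdot\,]_{\tau_{k+1}}\le Cs_k$, by (1) and (1.3). By (5.1), so do all the sweeps that lead from $F_{k+1}$ to $R_{\sigma'}G_0$, and from $F_k$ to $R_{\sigma'}G_{3m}$. Consecutive sweeps differ by a $\sigma'$-move.

Altogether, $F_{k+1}$ and $F_k$ are joined by $5m$ moves of size at most $s_k$. Every map $G$ in this new chain satisfies $[G]_{\tau_{k+1}}\le Cs_k$ and $d(G,\varphi)\le Cs_k$.

Let $\Phi_k$ be the concatenation of the isotopies from Lemma 5.6. Let $g_k$ be a fixed multiple of the sum of $|DG|$ over the new chain. Then (2) and (3) hold. ∎

We close with the postponed estimates.

*Proof of Lemma 5.4.* Let $\widetilde F$ be the map obtained after the harmonic replacements, before smoothing. Smoothing takes place in at most $C\sigma^{-2}$ disjoint patches. It contributes at most $C\sigma^{2q-2}\le C\sigma^q$ to the energies, and at most $C\sigma^2$ to distances. It therefore suffices to prove the estimates for $\widetilde F$.

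Let $u$ and $\tilde u$ be corresponding coordinates of $F$ and $\widetilde F$ in $U_z$. Both are bounded by $3\sigma$. Let $\zeta$ be a cut-off function for $B(x,r)$, equal to $1$ on $B(x,r/2)$, with $|\nabla\zeta|\le C/r$. If $|w|\le C\sigma$ and $\zeta^qw\in W^{1,q}_0(U_z)$, then the equation for $\tilde u$ gives

$$
\int_{U_z}\zeta^q|\nabla\tilde u|^{q-2}\nabla\tilde u\cdot\nabla w\le\frac{C\sigma}r\int_{U_z}\zeta^{q-1}|\nabla\tilde u|^{q-1}. \tag{5.3}
$$

*Proof of (1).* Take $w=\tilde u-u$. Young's inequality yields

$$
\int_{U_z}\zeta^q|\nabla\tilde u|^q\le C\int_{U_z}\zeta^q|\nabla u|^q+C(\sigma/r)^q\,|U_z\cap B(x,r)| .
$$

We sum over $z$ and use that $\widetilde F=F$ outside $U$.

*Proof of (2).* The disc $B(x,r)$ is connected, so it lies in a single $U_z$. We take $w=\tilde u$ in (5.3).

*Proof of (3).* Let $\beta=1-2/q>0$. We first show that for $x'\notin U$, $r=\tau(x')$ and $y\in B(x',r/2)$,

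$$
\operatorname{dist}\big(\widetilde F(y),F(x')\big)\le C\varepsilon\sigma+C\sigma\big(\operatorname{dist}(y,x')/r\big)^\beta. \tag{5.4}
$$

The set $F(B(x',r))$ has diameter at most $\varepsilon\sigma\le\sigma$, so it meets at most one disc $D(z,3\sigma)$ of the sweep. If it meets none, then (5.4) is clear. If it meets one, then in the chart about $z$ the functions

$$
w=\big(\pm(\tilde u-u(x'))-2\varepsilon\sigma\big)_+
$$

vanish on $B(x',r)\setminus U_z$, and in particular at $x'$. By (5.3) for the disc $B(x',r)$, we get $E(|\nabla w|;x',r/2)\le C\sigma^q$. Morrey's inequality then gives (5.4).

Now fix $x\in M$ and $\kappa\le1/64$. If $B(x,\sqrt\kappa\,\tau(x))\subset U$, then (2) and Morrey's inequality give

$$
\operatorname{diam}\widetilde F\big(B(x,\kappa\tau(x))\big)\le C\sigma\kappa^{\beta/2}.
$$

Otherwise that disc contains a point $x'\notin U$. Then $B(x,\kappa\tau(x))\subset B(x',4\sqrt\kappa\,\tau(x'))$, and (5.4) bounds the same diameter by $C\varepsilon\sigma+C\sigma\kappa^{\beta/2}$. It remains to choose $\kappa$ with $\kappa^{\beta/2}\le\varepsilon$. ∎
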